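\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}

\begin{document}

\title[Isoperimetry and uniqueness]{Isoperimetry and uniqueness for conformally compact Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first determine the best constant in the hyperbolic isoperimetric inequality on every asymptotically hyperbolic manifold $X^{n+1}$, $n\ge3$, with $\Ric\ge -n$. For a conformally compact Einstein manifold whose conformal infinity is of positive Yamabe type, it equals $(Y(\partial X)/Y(\Sp^n))^{n/2}$. This extends the relative volume inequality of Li, Qing and Shi from geodesic balls to arbitrary sets. It also gives a sharp lower bound for the Yamabe constant of the manifold obtained by gluing two Einstein fillings. In the second part we prove that a conformal manifold whose Yamabe constant is close to that of the round sphere has at most one conformally compact Einstein filling, with no further assumption on its topology or curvature.
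\end{abstract}

\maketitle

\section{Introduction}

The AdS/CFT correspondence raises the question of how much of a conformally compact Einstein manifold is determined by its conformal infinity. Following an idea of Dutta and Javaheri \cite{DJ}, Li, Qing and Shi \cite{LQS} showed that the Yamabe constant of the conformal infinity controls volume growth, and that it pinches the curvature when it is close to that of the sphere. Their motivation was the uniqueness of the Graham--Lee metrics \cite{GL}. In this paper we show that the Yamabe constant is in fact an isoperimetric constant of the interior. We then use this to obtain uniqueness from the Yamabe constant alone.

Throughout, $X$ is connected of dimension $n+1\ge4$, $M=\partial X$, $x$ is a defining function, $\omega=\Vol(\Sp^n)$ and $Y(\Sp^n)=n(n-1)\omega^{2/n}$. The area and volume of a hyperbolic ball are
$$
A(\rho)=\omega\sinh^n\rho,\qquad V(\rho)=\int_0^\rho A(s)\,ds .
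$$
Theorem 1.5 of \cite{LQS} concerns asymptotically hyperbolic (AH) manifolds of $C^3$ regularity with $Y(M,[\hat g])>0$ and
\begin{equation}\label{lqs-hyp}
\Ric[g^+]\ge-ng^+,\qquad R[g^+]+n(n+1)=o(x^2).
\end{equation}
It states that
\begin{equation}\label{lqs}
\Big(\frac{Y(M,[\hat g])}{Y(\Sp^n)}\Big)^{\frac n2}\le\frac{|\partial B(p,t)|}{A(t)}\le\frac{|B(p,t)|}{V(t)}\le1 ,
\end{equation}
where the last two inequalities are those of Bishop and Gromov.

We will assume only the Ricci bound. If $R[g^+]+n(n+1)=o(x)$, then $\kappa=\lim_{x\to0}x^{-2}(R[g^+]+n(n+1))$ exists (Lemma \ref{expansion}). With $\hat g=x^2g^+|_{TM}$ we put
$$
Y_\kappa=\inf_{\psi\ne0}\frac{\int_M\big(\frac{4(n-1)}{n-2}|\nabla\psi|^2+(R[\hat g]-\kappa)\psi^2\big)dv[\hat g]}{\big(\int_M|\psi|^{\frac{2n}{n-2}}dv[\hat g]\big)^{\frac{n-2}n}},
\qquad
\Theta=\Big(\frac{\max\{Y_\kappa,0\}}{Y(\Sp^n)}\Big)^{\frac n2}.
$$
Otherwise we put $\Theta=0$. Under the hypotheses of \cite{LQS} one has $\kappa=0$, and $\Theta$ is the left side of \eqref{lqs}. For $\theta>0$ define $I_\theta:[0,\infty)\to[0,\infty)$ by
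$$
I_\theta(\theta V(\rho))=\theta A(\rho).
$$
Thus $I_1$ is the isoperimetric profile of $\HH^{n+1}$. We write $P$ for the perimeter.

\begin{thm}\label{iso}
Suppose that $(X^{n+1},g^+)$ is AH of $C^3$ regularity with $\Ric[g^+]\ge-ng^+$, and let $\theta>0$. Then
\begin{equation}\label{iso-ineq}
P(\Omega)\ge I_\theta(|\Omega|)\quad\text{for all bounded measurable }\Omega\subset X
\end{equation}
if and only if $\theta\le\Theta$. If $\Theta>0$ and $P(\Omega)=I_\Theta(|\Omega|)$ for a bounded set of positive volume, then $X$ is the hyperbolic space and $\Omega$ is a geodesic ball, up to a null set.
\end{thm}

So the constant is optimal on each individual manifold. Integrating \eqref{iso-ineq} gives the following, in which the case of a point is \eqref{lqs}.

\begin{cor}\label{nbhd}
In the setting of Theorem \ref{iso}, assume $\Theta>0$. If $E\neq\emptyset$ is compact and $|E|=\Theta V(\rho)$ with $\rho\ge0$, then its $t$-neighborhood $E_t$ satisfies
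$$
|E_t|\ge\Theta V(\rho+t),\qquad P(E_t)\ge\Theta A(\rho+t)\qquad(t>0).
$$
\end{cor}

That $P(\Omega)-n|\Omega|$ is governed by the Yamabe functional for domains close to infinity was observed in \cite{SW,WY}. The closest earlier result to Theorem \ref{iso} that we know is the linear inequality $P(\Omega)\ge n|\Omega|$ for nonnegative Yamabe type; see Hijazi, Montiel and Raulot \cite{HMR}. Wang and Zhou \cite{WZ} refined \eqref{lqs} in another direction: they bound volumes of balls by fractional Yamabe constants, which depend on the filling.

We deduce Theorem \ref{iso}, in the manner of Kleiner \cite{Kl}, from a Willmore inequality.

\begin{thm}\label{willmore}
In the setting of Theorem \ref{iso}, the outward mean curvature $H$ of any bounded smooth domain $\Omega$ satisfies
$$
\int_{\partial\Omega\cap\{H>n\}}\Big(\frac{H^2}{n^2}-1\Big)^{\frac n2}\ge\Theta\,\omega .
$$
\end{thm}

For $\Ric\ge0$ the analogues of Theorems \ref{willmore} and \ref{iso} are in \cite{AFM} and \cite{Br}. For $\Ric\ge-n$ a different Willmore-type inequality, whose constant depends on the domain, is in \cite{JY}.

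Next we turn to Einstein metrics. By a \emph{filling} of a smooth closed conformal manifold $(M,[\hat g])$ we mean a conformally compact Einstein manifold whose conformal infinity is identified with $(M,[\hat g])$. The compactifications of two fillings glue to a closed manifold $Z=\overline{X_1}\cup_M\overline{X_2}$ with a $C^2$ metric $\bar g$.

\begin{thm}\label{glue}
For any two fillings of $(M^n,[\hat g])$ with $Y(M,[\hat g])>0$,
$$
\frac{Y(Z,[\bar g])}{Y(\Sp^{n+1})}\ge\Big(\frac{Y(M,[\hat g])}{Y(\Sp^n)}\Big)^{\frac n{n+1}} .
$$
\end{thm}

Taking $X_1=X_2$ and only even test functions, one recovers for $n\ge3$ the sharp bound on the type-I Escobar--Yamabe constant that was conjectured by Chang and recently proved by Wu \cite{Wu}. The freedom to take $X_1\ne X_2$ leads to our second main result.

\begin{thm}\label{unique}
For each $n\ge3$ there is $\delta=\delta(n)\in(0,1)$ with the following property. Suppose that $(M^n,[\hat g])$ is a smooth closed conformal manifold with
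\begin{equation}\label{large}
Y(M,[\hat g])\ge(1-\delta)Y(\Sp^n).
\end{equation}
Then any two fillings of $(M,[\hat g])$ are isometric, by an isometry that extends continuously to the identity of $M$.
\end{thm}

Under \eqref{large}, Theorem 1.8 of \cite{LQS} gives curvature pinching, while the rigidity theorem there requires the round sphere itself. Uniqueness has since been proved for conformal classes smoothly close to the round one \cite{CGQ,CGJQ}, for certain homogeneous classes \cite{Li}, and near long cylinders $\Sp^1\times\Sp^{n-1}$ \cite{CYZ}. Condition \eqref{large} involves no reference metric and no curvature bound on $\hat g$. It also allows infinitely many topological types, for instance all connected sums of copies of $\Sp^1\times\Sp^{n-1}$ \cite{Ko}.

\begin{cor}\label{cor}
(i) Under \eqref{large}, every conformal diffeomorphism of $(M,[\hat g])$ extends to an isometry of any filling.

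(ii) Suppose that $(X^4,g^+)$ fills a conformal manifold of positive Yamabe type and has renormalized volume at least $(1-\delta(3))\frac{4\pi^2}3$. Then it is the only filling.
\end{cor}

Some threshold is needed in Theorem \ref{unique}. The product of $\Sp^2$ with a circle of length $2\pi/\sqrt3$ has $\Theta=4/9$, and it has both a hyperbolic and an AdS-Schwarzschild filling \cite{HP}. Our $\delta$ comes from a compactness argument. We do not determine its best value, and we do not address existence.

The proof of Theorem \ref{unique} studies the Green's function $G(p,q)$ of $Z$ with $p\in X_1$ and $q\in X_2$. Symmetrization and the positive mass theorem bound an associated energy from opposite sides. This forces $G(p,\cdot)$ to have a single peak in $X_2$, and sending $p$ to the peak is almost an isometry. Applying the positive mass theorem to a doubling goes back to Qing \cite{Q}.

The paper is organized as follows. Section 2 collects basic facts. In Section 3 we prove Theorems \ref{willmore} and \ref{iso}, and in Section 4 Theorem \ref{glue}. In Section 5 we prove Theorem \ref{unique}, granting an estimate of the Green's function which is established in Section 6.

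\section{Preliminaries}

A smooth metric $g^+$ on the interior $X$ of a compact manifold with boundary is \emph{AH of $C^k$ regularity} if, for a smooth defining function $x$, $\bar g=x^2g^+$ extends to a $C^k$ metric on $\overline X$ with $|dx|_{\bar g}=1$ on $M$. It is \emph{conformally compact Einstein} if $k\ge2$ and $\Ric[g^+]=-ng^+$. Its conformal infinity is \emph{smooth} if $\bar g|_{TM}$ is smooth.

For $k=3$, each smooth positive multiple $\hat g$ of $\bar g|_{TM}$ has a geodesic defining function $x$. For it, $x$ and $\bar g=x^2g^+$ are $C^2$ and $|dx|_{\bar g}=1$ near $M$ (cf. \cite{Lee,LQS}). Near $M$ we then have $g^+=dr^2+x^{-2}g_x$, where $r=-\log x$ and $g_x\to\hat g$ uniformly. For large $T$ let $\Sigma_T=\{r=T\}$, and let $X_T$ be the compact region it bounds.

\begin{lem}\label{expansion}
Suppose that $(X,g^+)$ is AH of $C^3$ regularity with $\Ric[g^+]\ge-ng^+$. If $R[g^+]+n(n+1)=o(x)$, then $\kappa$ exists and is continuous, and with $S=R[\hat g]-\kappa$,
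\begin{equation}\label{hess}
\nabla^2r=g^+-dr^2+O(x^2),\qquad \Delta r=n+\frac{S}{2(n-1)}x^2+o(x^2).
\end{equation}
Otherwise $\Delta r=n-bx+o(x)$ for a continuous function $b\ge0$ on $M$ with $b\not\equiv0$.
\end{lem}

\begin{proof}
The conformal transformation laws give
\begin{gather*}
\nabla^2r=g^+-dr^2-x^{-1}\bar\nabla^2x,\qquad \Delta r=n-x\bar\Delta x,\\
0\le\Ric[g^+]+ng^+=\Ric[\bar g]+x^{-1}\big((n-1)\bar\nabla^2x+(\bar\Delta x)\bar g\big),\\
0\le R[g^+]+n(n+1)=x^2R[\bar g]+2nx\bar\Delta x .
\end{gather*}
Hence $b=\bar\Delta x|_M\ge0$, and $b\equiv0$ exactly when $R[g^+]+n(n+1)=o(x)$. In that case $\bar\nabla^2x$ is nonnegative and trace free along $M$, so it vanishes there. Let $\mu=\Ric[\bar g](\partial_x,\partial_x)|_M$. The Riccati equation gives $|\bar\nabla^2x|_{\bar g}=O(x)$ and $\bar\Delta x=-\mu x+o(x)$. By the Gauss equation, $\kappa=R[\bar g]-2n\mu=R[\hat g]-2(n-1)\mu$, and \eqref{hess} follows.
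\end{proof}

Since $\kappa$ has conformal weight $-2$, $Y_\kappa$ is conformally invariant, and
\begin{equation}\label{Ykappa}
Y_\kappa=\inf_{\hat g}\ \Vol(M,\hat g)^{\frac2n-1}\int_MS\,dv[\hat g].
\end{equation}
We have $I_\theta'(\theta V(\rho))=n\coth\rho$. So $I_\theta$ is increasing and concave, and $I_\theta(v)=\theta I_1(v/\theta)$ increases with $\theta$. From $A'-nA=n\omega e^{-\rho}\sinh^{n-1}\rho$ we get
\begin{equation}\label{Iasym}
I_\theta(v)-nv=\Big(\frac{n(\theta\omega)^{2/n}}{2(n-2)}+o(1)\Big)(nv)^{1-\frac2n}\qquad(v\to\infty).
\end{equation}

We will use three known results. The first is the regularity theory of almost minimizing boundaries. Its last assertion is Gromov's observation that a minimizing tangent cone contained in a half-space is flat.

\begin{lem}[\cite{Ma,Mo,Gro}]\label{gmt}
Let $w$ be smooth. Suppose that a bounded set $E$ of positive volume minimizes $P(E)-I_\theta(|E|)+\int_Ew$ with respect to changes in a neighborhood of $\overline E$. After modification on a null set, $E$ is compact and is a smooth domain near each point of a relatively open set $\Sigma\subset\partial E$. Moreover $P(E)=|\Sigma|$, and $H=I_\theta'(|E|)-w$ on $\Sigma$. Every point of $\partial E$ that is nearest to some point of $X\setminus\partial E$ lies in $\Sigma$.
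\end{lem}

\begin{lem}[\cite{CDLS,FG}]\label{FG}
Let $(X,g^+)$ be a filling of $(M,[\hat g])$. In a suitable collar, $g^+=x^{-2}(dx^2+g_x)$, where $g_x$ is a smooth function of $x$ for odd $n$, and of $(x,x^n\log x)$ for even $n$. The terms of order less than $n$ in its expansion are even in $x$ and determined by $\hat g$. For $n=3$ one has $dv[g_x]=(1-\frac18R[\hat g]x^2+O(x^4))dv[\hat g]$.
\end{lem}

In particular fillings have $C^3$ regularity. The third result is the positive mass theorem, which we use only in Section 6. See \cite{Sch} for dimensions at most seven and \cite{SY,BW} for all dimensions.

\begin{thm}\label{pmt}
Suppose that a smooth closed connected Riemannian $(n+1)$-manifold has positive conformal Laplacian and is flat near $p$. Then, in Euclidean coordinates $y$ centered at $p$, its Green's function with pole $p$ is $\frac{|y|^{1-n}}{(n-1)\omega}+m+O(|y|)$ with $m\ge0$.
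\end{thm}

\section{Isoperimetric inequalities on AH manifolds}

In this section $(X,g^+)$ is as in Theorem \ref{iso}. We begin with a version of Theorem \ref{willmore} that allows singular boundaries. The Yamabe test function and the angle estimate \eqref{angle} come from \cite{DJ,LQS}, where the distance to a point is used. We avoid any analysis of the cut locus by using the Laplacian comparison distributionally on open regions, as is done for the distance to a point in \cite{MWYZ}.

\begin{prop}\label{will}
Suppose that $E\ne\emptyset$ is compact and is a smooth domain near each point of a relatively open set $\Sigma\subset\partial E$. Suppose also that every point of $E$ nearest to some point of $X\setminus E$ lies in $\Sigma$. Then
$$
\mathcal W:=\int_{\Sigma\cap\{H>n\}}\Big(\frac{H^2}{n^2}-1\Big)^{\frac n2}\ge\Theta\,\omega .
$$
\end{prop}

\begin{proof}
We may assume $\Theta>0$ and $\mathcal W<\infty$. Put $t=d(\cdot,E)$, $\eta=H/n$, and $J(y,s)=\cosh s+\eta(y)\sinh s$ for $y\in\Sigma$. Along minimizing normal geodesics, the Jacobian of the normal exponential map is at most $J^n$, and the parallel hypersurfaces have mean curvature at most $n\partial_sJ/J$ \cite{HK}. Almost every point of $X\setminus E$ has a unique foot point $y$ and is not focal. At such a point set
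$$
D=\frac{n(\eta(y)-1)_+e^{-t}}{J(y,t)}=\Big(n\frac{\partial_sJ}{J}(y,t)-n\Big)_+ .
$$
There $t$ has a smooth upper support function with Laplacian at most $n+D$. Since $t$ is locally semiconcave on $X\setminus E$, the singular part of its Laplacian is nonpositive. Hence
\begin{equation}\label{lap}
\Delta t\le n+D\quad\text{on $X\setminus E$ in the sense of distributions.}
\end{equation}

Let $\sigma=1-\langle\nabla t,\nabla r\rangle=\frac12|\nabla(r-t)|^2$. We claim that, near infinity,
\begin{equation}\label{angle}
|r-t|\le C,\qquad 0\le\sigma\le Ce^{-2r}\quad\text{a.e.}
\end{equation}
The first bound is the triangle inequality. For the second, use \eqref{hess} to choose $C_0$ and $r_0$ such that $E$ lies in the interior of $X_{r_0}$, $C_0e^{-2r_0}\le\frac12$, and $\nabla^2r\ge(1-C_0e^{-2r})(g^+-dr^2)$ for $r\ge r_0$. Follow a minimizing geodesic from $E$ after its last crossing of $\Sigma_{r_0}$. There $\phi=dr/ds$ starts nonnegative and satisfies $\phi'\ge(1-C_0e^{-2r})(1-\phi^2)$. So $\phi\ge0$, and $(1-\phi^2)\exp(2r+C_0e^{-2r})$ is nonincreasing. As $\sigma=1-\phi\le1-\phi^2$, this proves \eqref{angle}.

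Let $f=e^{-(n-2)t}$. Let $\chi=\chi(r)$ be the piecewise linear cutoff equal to $1$ on $[T+1,2T-1]$ and to $0$ outside $[T,2T]$. Testing \eqref{lap} with $\chi f$ gives
$$
\int\langle\nabla(r-t),\nabla(\chi f)\rangle\le\int\chi f\,(n+D-\Delta r).
$$
The integrand on the left is $(\chi'+(n-2)\chi)f\sigma$, and $f\sigma\le Ce^{-nr}$. Therefore, as $T\to\infty$,
\begin{equation}\label{key}
\int\chi f\big((n-2)\sigma+\Delta r-n\big)\le\int\chi fD+O(1).
\end{equation}

Put $\psi=e^{\frac{n-2}2(r-t)}$. It is nondecreasing in $r$ and lies between two positive constants, so
$$
\int_{\Sigma_r}e^{-nt}=\int_M\psi^{\frac{2n}{n-2}}dv[g_x]\longrightarrow\ell\in(0,\infty).
$$
By \eqref{angle}, the restrictions of $\psi$ to the slices are uniformly Lipschitz on $(M,\hat g)$. We have $f=x^{n-2}\psi^2$ and $\psi^2\sigma\ge\frac{2x^2}{(n-2)^2}|d_M\psi|^2_{g_x}$. So \eqref{hess} gives, for almost every large $r$,
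\begin{align*}
\int_{\Sigma_r}f\big((n-2)\sigma+\Delta r-n\big)
&\ge\int_M\Big(\frac{2|d_M\psi|^2}{n-2}+\frac{S\psi^2}{2(n-1)}\Big)dv[\hat g]-o(1)\\
&\ge\frac{Y_\kappa}{2(n-1)}\ell^{1-\frac2n}-o(1).
\end{align*}
Thus the left side of \eqref{key} is at least $\frac n2(\Theta\omega)^{2/n}\ell^{1-2/n}T-o(T)$.

Where $\eta>1$ we have $e^{-s}J\le\frac{1+\eta}2$. The Jacobian bound then yields
\begin{align*}
\int_{\{T\le r\le2T\}}D^{\frac n2}
&\le\int_{\Sigma\cap\{\eta>1\}}\int_{T-C}^{2T+C}\big(n(\eta-1)e^{-s}J\big)^{\frac n2}ds\\
&\le(T+2C)\Big(\frac n2\Big)^{\frac n2}\mathcal W .
\end{align*}
By H\"older's inequality, the right side of \eqref{key} is at most $\frac n2\mathcal W^{2/n}\ell^{1-2/n}T+o(T)$. Dividing by $T$ and letting $T\to\infty$ finishes the proof.
\end{proof}

Theorem \ref{willmore} is the case $E=\overline\Omega$. We can now prove the isoperimetric inequality.

\medskip
\noindent{\it Proof of Theorem \ref{iso} and Corollary \ref{nbhd}.}
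Assume first that $\Theta>0$, and write $I=I_\Theta$. Suppose that a bounded set $\Omega$ has $P(\Omega)-I(|\Omega|)=-\beta<0$. Let $v_0=I^{-1}(\beta)$. Choose $T$ with $\Omega\subset X_T$ and $\Delta r>0$ for $r\ge T$. Choose a smooth $w\ge0$ with $w=0$ on $X_T$ and $w>\beta/v_0$ outside $X_{T+1}$. By compactness in $BV$, the functional
$$
\mathcal F(E)=P(E)-I(|E|)+\int_Ew
$$
has a minimizer $E$ among subsets of $X_{T+2}$. Since $\mathcal F(E)\le-\beta$, we have $|E|\ge v_0$.

For almost every $T'\in(T+1,T+2)$, the set $E'=E\cap X_{T'}$ satisfies $P(E')\le P(E)$, by the divergence theorem for $\nabla r$ on $E\setminus E'$. By concavity,
$$
I(|E|)-I(|E'|)\le\frac{I(|E|)}{|E|}|E\setminus E'|\le\frac\beta{v_0}|E\setminus E'|.
$$
So minimality forces $|E\setminus E'|=0$, and Lemma \ref{gmt} applies. Writing $|E|=\Theta V(\rho)$, we get $H\le n\coth\rho$ on $\Sigma$. Proposition \ref{will} now gives $\Theta\omega\le P(E)\sinh^{-n}\rho$, that is, $P(E)\ge I(|E|)$. This contradicts $\mathcal F(E)<0$. Hence \eqref{iso-ineq} holds for $\theta=\Theta$, and so for all $\theta\le\Theta$.

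In Corollary \ref{nbhd}, the coarea formula gives $\frac d{dt}|E_t|=P(E_t)\ge I(|E_t|)$ for almost every $t>0$. So the increasing function $V^{-1}(|E_t|/\Theta)$ has derivative at least $1$ almost everywhere. This is the volume bound, and \eqref{iso-ineq} then gives the perimeter bound.

Conversely, assume \eqref{iso-ineq} for some $\theta>0$. For any representative $\hat g$,
\begin{gather*}
|\Sigma_T|-n|X_T|=\int_{X_T\setminus X_{r_0}}(\Delta r-n)+O(1),\\
n|X_T|=e^{nT}(\Vol(M,\hat g)+o(1)).
\end{gather*}
In the second case of Lemma \ref{expansion}, the first expression tends to $-\infty$, which is impossible. So \eqref{hess} holds, and that expression equals $\frac{e^{(n-2)T}}{2(n-1)(n-2)}(\int_MS\,dv[\hat g]+o(1))$. Comparison with \eqref{Iasym} gives
$$
\int_MS\,dv[\hat g]\ge n(n-1)(\theta\omega)^{\frac2n}\Vol(M,\hat g)^{1-\frac2n}.
$$
By \eqref{Ykappa}, $\theta\le\Theta$.

Finally, suppose that $|\Omega|=\Theta V(\rho)>0$ and $P(\Omega)=\Theta A(\rho)$. Then $\Omega$ minimizes $P-I(|\cdot|)$, and Lemma \ref{gmt} gives $H=n\coth\rho$. Let $\tau$ be the distance to $\partial\Omega$ inside $\Omega$. The Jacobian of the inward normal exponential map at distance $s$ is at most $A(\rho-s)/A(\rho)$. So $\tau\le\rho$, and
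$$
|\{s_1<\tau\le s_2\}|\le\Theta\big(V(\rho-s_1)-V(\rho-s_2)\big)\qquad(0\le s_1<s_2\le\rho).
$$
Equality holds for $(s_1,s_2)=(0,\rho)$, hence for all $s_1,s_2$. Therefore $\tau(p)=\rho$ at some point $p$, and $|B(p,s)|\le|\{\tau>\rho-s\}|=\Theta V(s)$. Letting $s\to0$ gives $\Theta\ge1$. By Corollary \ref{nbhd} and the equality case of Bishop's theorem, $\Theta=1$ and $X=\HH^{n+1}$. The set $\Omega$ contains $B(p,\rho)$ and has the same volume, so the two agree up to a null set.
\qed

\section{Gluing two conformally compact Einstein manifolds}

Let $(X_1,g_1^+)$ and $(X_2,g_2^+)$ be fillings of $(M,[\hat g])$ with $Y(M,[\hat g])>0$. They have the same $\Theta$. Extend the functions $x$ of Lemma \ref{FG} to smooth positive functions on $X_1$ and $X_2$. Glue the two collars, using $x$ on one side and $-x$ on the other as the normal coordinate. By Lemma \ref{FG}, the metrics $x^2g_i^+$ form a $C^2$ metric $\bar g$ on $Z$.

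Put $a=\frac{n-1}2$, $\lambda=\frac{n^2-1}4$ and $2^*=\frac{2(n+1)}{n-1}$. The conformal Laplacian of $g_i^+$ is $L=-\Delta-\lambda$. To $U\in H^1(Z)$ we associate the function $u=x^aU$ on $X_1\sqcup X_2$ and the energy
$$
\E(u)=\int_Z\Big(|\nabla U|^2+\frac{n-1}{4n}R\,U^2\Big)dv[\bar g].
$$
Integrals of $u$ refer to the metrics $g_i^+$, so that $\int|u|^{2^*}=\int_Z|U|^{2^*}dv[\bar g]$. The model is $\Sp^{n+1}$, glued from two copies of $\HH^{n+1}$. There we use $1/\cosh t$ in place of $x$, where $t$ is the distance to an origin $o$, and we denote the energy by $\E_0$.

For $u\ge0$ on $X_1\sqcup X_2$ tending to zero at infinity, let $u^*$ be the function on $\HH^{n+1}\sqcup\HH^{n+1}$ which, on the $i$-th copy, is radial and nonincreasing and satisfies
$$
\Theta\,|\{u^*>s\}|=|\{u>s\}\cap X_i|\qquad(s>0).
$$

\begin{lem}\label{sym}
If $U\in C^1(Z)$ is positive, then $U^*=u^*\cosh^at$ belongs to $H^1(\Sp^{n+1})$, and $\Theta\,\E_0(u^*)\le\E(u)$.
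\end{lem}

\begin{proof}
On a bounded $C^1$ domain $D\subset X_i$, integration by parts gives
\begin{equation}\label{parts}
\int_D\Big(|\nabla U|^2+\frac{n-1}{4n}RU^2\Big)dv[\bar g]=\int_D(|\nabla u|^2-\lambda u^2)-a\int_{\partial D}u^2\partial_\nu\log x .
\end{equation}
Take $D_i=\{u>s\}\cap X_i$ with $s$ small. Near infinity $\nabla\log u=-a\nabla r+O(x)$. So $\partial D_i$ is a $C^1$ graph over $M$, on which $x$ is comparable to $s^{1/a}$ and $\partial_\nu r=1+O(x^2)$. Its area is $O(s^{-n/a})$. Since $2a+2-n=1$, we obtain
$$
\E(u)=\lim_{s\to0}\sum_{i=1}^2\Big[\int_{D_i}(|\nabla u|^2-\lambda u^2)+as^2|\partial D_i|\Big].
$$

Write $|D_i|=\Theta V(\rho_i)$, and let $B_i=B(o,\rho_i)$ in the $i$-th copy. Theorem \ref{iso} gives $|\partial D_i|\ge\Theta A(\rho_i)$. By the usual coarea argument (cf. \cite{BM}) applied to $(u-s)_+$, it also shows that $u^*$ is Lipschitz on $B_i$ and that $\int_{D_i}|\nabla u|^2\ge\Theta\int_{B_i}|\nabla u^*|^2$. Moreover $\int_{D_i}u^2=\Theta\int_{B_i}(u^*)^2$. So the $i$-th bracket is at least $\Theta$ times
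$$
\int_{B_i}(|\nabla u^*|^2-\lambda(u^*)^2)+as^2A(\rho_i)\ \ge\ \int_{B_i}\big(|\nabla U^*|^2+\lambda(U^*)^2\big)dv[g_{\Sp}].
$$
The last step is \eqref{parts} in the model, together with $\tanh\rho_i\le1$.

It remains to check that the two halves of $U^*$ match on the equator. The radii $\rho_i$ depend continuously on small $s$, and $n|D_i|=s^{-n/a}(\int_MU^{n/a}dv[\hat g]+o(1))$. Hence
$$
U^*|_{\partial B_i}=s\cosh^a\rho_i\longrightarrow\Big(\frac1{\Theta\omega}\int_MU^{n/a}dv[\hat g]\Big)^{a/n},
$$
and this limit does not depend on $i$.
\end{proof}

\noindent{\it Proof of Theorem \ref{glue}.}
It suffices to test with positive $U\in C^1(Z)$. By Lemma \ref{sym} and the sharp Sobolev inequality on the sphere,
\begin{equation}\label{sob}
\tfrac{4n}{n-1}\E(u)\ge\Theta\,Y(\Sp^{n+1})\|u^*\|_{2^*}^2=\Theta^{\frac2{n+1}}Y(\Sp^{n+1})\|u\|_{2^*}^2 .
\end{equation}
This is the assertion.\qed

\section{Uniqueness when the conformal infinity has large Yamabe constant}

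We will repeatedly use the following form of the pinching theorem.

\begin{lem}[{\cite[Theorem 1.8]{LQS}}]\label{pinch}
Suppose that $X_j$ are fillings with $\Theta_j\to1$ and that $p_j\in X_j$ are arbitrary. Then $(X_j,p_j)\to(\HH^{n+1},o)$ in the smooth Cheeger--Gromov topology.
\end{lem}

Indeed, the cited theorem says that the sectional curvatures tend uniformly to $-1$. By \eqref{lqs} there is no collapse, and balls in any limit have the same volume as in $\HH^{n+1}$. The Einstein equation makes the convergence smooth.

By Theorem \ref{glue}, the conformal Laplacian of $(Z,\bar g)$ is positive. So it has a positive symmetric Green's function $\bar G$, and
\begin{equation}\label{diag}
\bar G(p,q)\,d_{\bar g}(p,q)^{n-1}\to c_n:=\frac1{(n-1)\omega}\quad\text{uniformly as }d_{\bar g}(p,q)\to0 .
\end{equation}
Put $G(p,q)=x(p)^ax(q)^a\bar G(p,q)$. On $X_1\times X_2$ this function is smooth and solves $LG=0$ in each variable. In the model, $\bar G$ is $c_n$ times the chordal distance to the power $1-n$. So there $G=c_n(2\cosh d-2)^{-a}$ for two points in the same copy of $\HH^{n+1}$, and
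$$
G=\Phi(d),\qquad\Phi(d):=c_n(2\cosh d+2)^{-a},
$$
for two points in opposite copies. Here $d$ is the hyperbolic distance, the two copies being identified. Note that $\Phi$ decreases strictly to $0$ and that $\Phi''(0)<0$.

The following estimate will be proved in Section 6.

\begin{prop}\label{green}
For every $\epsilon>0$ there is $\delta=\delta(n,\epsilon)>0$ such that, if $\Theta\ge1-\delta$, then for each $p\in X_1$ there is $q\in X_2$ with
$$
\sup_{X_2}\big|G(p,\cdot)-\Phi(d(q,\cdot))\big|\le\epsilon .
$$
The same holds with $X_1$ and $X_2$ interchanged.
\end{prop}

Let $F_0$ be the map from the collar of $X_1$ to that of $X_2$ which is the identity in the coordinates of Lemma \ref{FG}.

\begin{lem}\label{almost}
For every $\epsilon>0$ there is $\delta=\delta(n,\epsilon)>0$ such that, if $\Theta\ge1-\delta$, then there is a diffeomorphism $F:X_1\to X_2$ which equals $F_0$ outside a compact set and satisfies $\|F^*g_2^+-g_1^+\|_{C^3(X_1,g_1^+)}\le\epsilon$.
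\end{lem}

\begin{proof}
For small $\delta$, Proposition \ref{green} shows that $G$ is bounded on $X_1\times X_2$ by a dimensional constant. It also shows that the sets $\{G(p,\cdot)\ge\frac12\Phi(0)\}\subset X_2$ are nonempty and have uniformly bounded diameter. Together with the implicit function theorem, this has the following consequence.

\smallskip
$(*)$ Suppose that along a sequence of pointed pairs both fillings converge to $\HH^{n+1}$, and that $G(y,z)\to\Phi(d(\alpha(y),z))$ locally smoothly for an isometry $\alpha$. Then eventually, for $y$ in the unit ball about the base point, $G(y,\cdot)$ has a unique maximum point $F(y)$ on all of $X_2$. This maximum is nondegenerate, and $F\to\alpha$ smoothly on that ball.
\smallskip

Take any sequence of pairs with $\Theta_j\to1$, any points $p_j\in X_{1,j}$, and maximum points $q_j\in X_{2,j}$ of $G(p_j,\cdot)$. By Lemma \ref{pinch} and elliptic estimates, a subsequence of the functions $G$ converges locally smoothly to a function $G_\infty$ on $\HH^{n+1}\times\HH^{n+1}$. We have $G_\infty(o,o)=\Phi(0)$, so $G_\infty>0$ by the Harnack inequality.

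Let $y_j\to y$, and let $z_j$ be the points that Proposition \ref{green} attaches to $y_j$, with errors tending to zero. Since $G(y_j,q_j)\to G_\infty(y,o)>0$, the distances $d(z_j,q_j)$ are bounded. Hence $G_\infty(y,\cdot)=\Phi(d(\alpha(y),\cdot))$ for some point $\alpha(y)$. In the same way, $G_\infty(\cdot,z)=\Phi(d(\cdot,\beta(z)))$ for some point $\beta(z)$. Therefore
$$
d(\alpha(y),z)=d(y,\beta(z))\quad\text{for all }y,z.
$$
It follows that $\beta=\alpha^{-1}$ and that $\alpha$ is an isometry, so $(*)$ applies. As the sequence was arbitrary, for small $\delta$ the maximum point defines a smooth map $F:X_1\to X_2$ with $\|F^*g_2^+-g_1^+\|_{C^3}\le\epsilon$.

Now fix such a pair, and let $p_j\in X_1$ tend to $M$. Based at $p_j$ and $F_0(p_j)$, both fillings converge, in rescaled collar coordinates, to the upper half-space model. By \eqref{diag}, for $y=(y_0,y')$ and $z=(z_0,z')$,
$$
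G(y,z)\to c_n\Big(\frac{y_0z_0}{|y'-z'|^2+(y_0+z_0)^2}\Big)^a=\Phi(d(y,z)).
$$
The convergence is locally uniform, hence locally smooth. By $(*)$, near infinity $F=F_0\circ\exp\xi$ for a vector field $\xi$ that tends to zero with all its covariant derivatives. Multiply $\xi$ by a cutoff that drops from $1$ to $0$ on $\{T\le r\le T+1\}$. For large $T$ this preserves the $C^3$ bound, and it makes $F=F_0$ outside a compact set.

We may assume that $\epsilon$ is small. The new map is then a proper local diffeomorphism, hence a covering. Points of $X_2$ close to $M$ have exactly one preimage, so it is a diffeomorphism.
\end{proof}

The next lemma combines the harmonic map gauge with Koiso's Bochner formula \cite{Koi}. Arguments of this kind are standard. What we need is that $\epsilon_0$ depends neither on the manifold nor on the size of the $H^1$ norm.

\begin{lem}\label{local}
There is $\epsilon_0=\epsilon_0(n)>0$ with the following property. Suppose that $g$ and $g'$ are complete Einstein metrics on $X^{n+1}$ with Einstein constant $-n$. Suppose that $g$ has injectivity radius at least $1$ and sectional curvatures within $\epsilon_0$ of $-1$. If $k=g'-g$ satisfies $\|k\|_{C^3}\le\epsilon_0$ and $k\in H^1(X,g)$, then $g'=\varphi^*g$ for a diffeomorphism $\varphi$ that moves points by at most $1$.
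\end{lem}

\begin{proof}
Norms and derivatives refer to $g$, and constants depend only on $n$. Since $g$ is Einstein, all covariant derivatives of its curvature are bounded. For a small vector field $\xi$, consider the map $\varphi=\exp\xi:(X,g')\to(X,g)$. Its tension field, transported back along the geodesics $s\mapsto\exp(s\xi)$, has the form
$$
-(\nabla^*\nabla+n)\xi+Q(\xi,k).
$$
Here $Q$ is a smooth function of $\xi,\nabla\xi,\nabla^2\xi,k,\nabla k$ with uniformly bounded derivatives. For $k=0$ it vanishes to second order at $\xi=0$.

The operator $\nabla^*\nabla+n$ has an inverse, obtained from Dirichlet problems on an exhaustion. It is bounded from $C^{1,1/2}$ to $C^{3,1/2}$ by the maximum principle and Schauder estimates. It is also bounded from $L^2$ to $H^2$ by the energy estimate and local elliptic estimates. So, for suitable $C_1$ and small $\epsilon_0$, the map $\mathcal T\xi=(\nabla^*\nabla+n)^{-1}Q(\xi,k)$ is a contraction of the ball $\|\xi\|_{C^{3,1/2}}\le C_1\epsilon_0$. On that ball
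$$
|Q|\le C(|k|+|\nabla k|)+C\epsilon_0(|\xi|+|\nabla\xi|+|\nabla^2\xi|),
$$
and hence $\|\mathcal T\xi\|_{H^2}\le C\|k\|_{H^1}+\frac12\|\xi\|_{H^2}$. The iterates of $0$ are thus bounded in $H^2$, so the fixed point $\xi$ lies in $H^2$.

The corresponding map $\varphi$ is harmonic. It is a proper local diffeomorphism homotopic to the identity, hence a diffeomorphism. Put $\tilde g=(\varphi^{-1})^*g'$ and $h=\tilde g-g$. Then $\|h\|_{C^2}\le C\epsilon_0$ and $h\in H^1$. The identity map $(X,\tilde g)\to(X,g)$ is harmonic, so the Einstein equation for $\tilde g$ takes the DeTurck form (cf. \cite[Lemma 2.1]{Shi})
$$
\tilde g^{ij}\nabla_i\nabla_jh+2\mathring Rh=O(|h|^2+|\nabla h|^2),
$$
where $(\mathring Rh)_{ij}=R_{ipjq}h^{pq}=h_{ij}-(\operatorname{tr}h)g_{ij}+O(\epsilon_0|h|)$.

Let $B=\int\langle\mathring Rh,h\rangle$, so that $B\le(1+C\epsilon_0)\|h\|_2^2$. We pair the equation with $h$ and integrate by parts, which is allowed since $h\in H^1$ and $g$ is complete. This gives
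$$
\|\nabla h\|_2^2\le2B+C\epsilon_0\big(\|h\|_2^2+\|\nabla h\|_2^2\big),
$$
and in particular $\|\nabla h\|_2^2\le3\|h\|_2^2$. Koiso's formula reads
$$
\|\nabla h\|_2^2-n\|h\|_2^2-B=\int\Big(\frac12|\nabla_ih_{jl}-\nabla_jh_{il}|^2+|\operatorname{div}h|^2\Big)\ge0 .
$$
Combining these, $n\|h\|_2^2\le B+C\epsilon_0\|h\|_2^2\le(1+C\epsilon_0)\|h\|_2^2$. Thus $h=0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{unique}.}
For small $\delta$, Lemma \ref{pinch} gives the curvature and injectivity radius hypotheses of Lemma \ref{local} for $g=g_1^+$. Let $F$ be given by Lemma \ref{almost} with $\epsilon=\epsilon_0$, and let $g'=F^*g_2^+$. Since $F=F_0$ near infinity, Lemma \ref{FG} gives $|k|+|\nabla k|=O(x^{n-1})$. As $2(n-1)>n$, we have $k\in H^1$. By Lemma \ref{local}, $F\circ\varphi^{-1}$ is an isometry. Near infinity it stays within bounded distance of $F_0$, so it extends continuously to the identity of $M$.\qed

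\medskip
\noindent{\it Proof of Corollary \ref{cor}.}
For (i), apply Theorem \ref{unique} to two copies of the filling whose boundaries are identified by the given conformal diffeomorphism.

For (ii), let $\hat g$ be a Yamabe minimizer with $R[\hat g]=6$, so that $\Vol(M,\hat g)=\Theta\omega$. The renormalized volume $V_{\rm ren}$ is the constant term in the expansion of $|\{x>\epsilon\}|$ as $\epsilon\to0$. Applying Lemma \ref{FG} to $X$ and to $\HH^4$, we see that $\Omega=\{x>2e^{-\rho}\}$ satisfies
$$
P(\Omega)=\Theta A(\rho)+o(1),\qquad|\Omega|=\Theta V(\rho)+V_{\rm ren}-\tfrac{4\pi^2}3\Theta+o(1)
$$
as $\rho\to\infty$. Since $I_\Theta'\ge3$, Theorem \ref{iso} gives $V_{\rm ren}\le\frac{4\pi^2}3\Theta$. Hence $\Theta\ge1-\delta$, which implies \eqref{large}.\qed

\section{Estimates of the Green's function}

In this section we prove Proposition \ref{green}. Take a sequence of pairs of fillings with $\Theta_j\to1$, and points $p_j\in X_{1,j}$. It suffices to find, along a subsequence, points $q_j\in X_{2,j}$ for which the supremum in the proposition tends to zero.

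The function $\Phi(t)$ is a regular radial solution of $Lv=0$ on $\HH^{n+1}$. So the spherical means about $o$ of any solution $v$ are $v(o)\Phi(t)/\Phi(0)$. Fix a smooth radial nonincreasing function $\zeta\ge0$ supported in $B(o,1)$, with $\int\zeta\Phi=\Phi(0)$. Then
\begin{equation}\label{mean}
\int\zeta v=v(o)\quad\text{whenever $Lv=0$ on $B(o,2)\subset\HH^{n+1}$.}
\end{equation}

Let $\zeta_j=\zeta(d(p_j,\cdot))$ on $X_{1,j}$ and $\zeta_j=0$ on $X_{2,j}$. The functional
$$
\J_j(u)=\E(u)-2\int\zeta_ju
$$
is minimized by $u_j=\int G(y,\cdot)\zeta_j(y)\,dy$, and
\begin{equation}\label{minJ}
-\min\J_j=\iint G(y,z)\zeta_j(y)\zeta_j(z)=\sup_{u\ge0,\ u\ne0}\frac{(\int\zeta_ju)^2}{\E(u)} .
\end{equation}
The function $x^{-a}u_j$ is positive and $C^1$ on $Z_j$, by $W^{2,p}$ regularity. Let $\J_0$ and $u_0$ be the corresponding objects in the model. By \eqref{mean}, $u_0=\Phi(t)$ on the second copy of $\HH^{n+1}$.

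\subsection{The upper bound from the positive mass theorem}

\begin{lem}\label{upper}
We have $\limsup_{j\to\infty}\min\J_j\le\min\J_0$.
\end{lem}

\begin{proof}
Write $B_s=B(p_j,s)$. We first show that
\begin{equation}\label{coercive}
\int_{B_3}(|\nabla u|^2+u^2)\le C\,\E(u)
\end{equation}
with $C$ independent of $j$. The term $u^2$ is controlled by \eqref{sob}. For the gradient, let $w>0$ be the Green's potential of a nonnegative bump function supported in $X_{2,j}$. Then $Lw=0$ on $X_{1,j}$, so $|\nabla\log w|\le C$ on $B_3$ by the Harnack inequality and interior estimates. Since $x^{-a}w$ is a positive supersolution on $Z_j$, integration by parts gives
$$
\E(u)\ge\int w^2|\nabla(u/w)|^2\ge\int_{B_3}|\nabla u-u\nabla\log w|^2 .
$$
This proves \eqref{coercive}.

By Lemma \ref{pinch}, in normal coordinates at $p_j$ we can change $g_{1,j}^+$ inside $B_3$, by $o(1)$ in $C^2$, so that it becomes exactly hyperbolic on $B_2$. By \eqref{coercive}, this multiplies $\E(u)$ by $1+o(1)$, uniformly in $u$. Next, for each fixed $j$, approximate the compactified metric near $M$ by a smooth one, so closely in $C^2$ that the same remains true. The result is a smooth metric on $Z_j$ with positive conformal Laplacian. Denote its Green's function and functional, formed as above, by $G'$ and $\J_j'$. By \eqref{minJ},
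$$
\min\J_j=(1+o(1))\min\J_j'.
$$

On $B_2\times B_2$ write
$$
G'(y,z)=c_n(2\cosh d(y,z)-2)^{-a}+\Gamma(y,z).
$$
Then $\Gamma$ solves $L\Gamma=0$ in each variable. In the flat metric of the Poincar\'e ball, the first term becomes exactly $c_n|y-z|^{1-n}$. So $\Gamma(p_j,p_j)$ is a positive multiple of the constant $m$ in Theorem \ref{pmt}, and is nonnegative. Using \eqref{minJ}, and \eqref{mean} in each variable, we obtain
$$
\min\J_j'=\min\J_0-\Gamma(p_j,p_j)\le\min\J_0 .
$$
The lemma follows.
\end{proof}

\subsection{Near equality in the symmetrization}

\begin{lem}\label{mass}
We have
$$
\lim_{j\to\infty}\int_{X_{2,j}}u_j^{2^*}=\int_{\HH^{n+1}}\Phi^{2^*},\qquad
\liminf_{j\to\infty}\ \max_{X_{2,j}}u_j\ge\Phi(0).
$$
\end{lem}

\begin{proof}
By Lemma \ref{sym}, the Hardy--Littlewood rearrangement inequality and Lemma \ref{upper},
$$
\Theta_j\Big(\E_0(u_j^*)-2\int\zeta_j^*u_j^*\Big)\le\J_j(u_j)\le\min\J_0+o(1).
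$$
By \eqref{lqs}, the functions $\zeta_j^*$ have uniformly bounded supports and converge uniformly to $\zeta$. As $\E_0$ is coercive, it follows first that $\E_0(u_j^*)$ is bounded, and then that
$$
\E_0(u_j^*-u_0)=\J_0(u_j^*)-\min\J_0\to0 .
$$
So $u_j^*\to\Phi$ in $L^{2^*}$ on the second copy of $\HH^{n+1}$. Both assertions now follow from the definition of $u_j^*$.
\end{proof}

\noindent{\it Proof of Proposition \ref{green}.}
Let $q_j$ be a maximum point of $u_j$ on $X_{2,j}$. There $Lu_j=0$. By Lemmas \ref{pinch} and \ref{mass}, a subsequence of $u_j$, based at $q_j$, converges locally smoothly to a solution $v\ge0$ on $\HH^{n+1}$ with
$$
v(o)\ge\Phi(0),\qquad\int v^{2^*}\le\int\Phi^{2^*}.
$$
By the first inequality, the spherical means of $v$ are at least $\Phi$. Jensen's inequality on each sphere, together with the second inequality, then forces $v=\Phi$.

In particular no $L^{2^*}$ mass is lost in the limit:
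$$
\lim_{T\to\infty}\ \lim_{j\to\infty}\int_{X_{2,j}\setminus B(q_j,T)}u_j^{2^*}=0 .
$$
By Lemma \ref{pinch}, the local estimate $u_j(z)\le C\|u_j\|_{L^{2^*}(B(z,1))}$ holds uniformly on $X_{2,j}$. Combining this with the local convergence, we get
$$
\sup_{X_{2,j}}|u_j-\Phi(d(q_j,\cdot))|\to0 .
$$

It remains to replace $u_j$ by $G(p_j,\cdot)$. For arbitrary $z_j\in X_{2,j}$, the functions $G(\cdot,z_j)/G(p_j,z_j)$ are positive solutions on $X_{1,j}$ equal to $1$ at $p_j$. By the Harnack inequality, they subconverge to a solution on $\HH^{n+1}$. So \eqref{mean} gives $u_j(z_j)/G(p_j,z_j)\to1$. Hence $u_j/G(p_j,\cdot)\to1$ uniformly on $X_{2,j}$. Since the $u_j$ are uniformly bounded there, the proof is complete.\qed

\end{document}
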